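\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\CG}{\mathcal{CG}(S)}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\parskip=\medskipamount

\begin{document}
\title[A sharp tail condition]{A sharp tail condition for the Poisson boundary of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the Poisson boundary of a non-elementary random walk on the mapping class group with a stationary measure on the minimal filling geodesic laminations of one topological type. It suffices that either the entropy is finite, or the probability of a step of length more than $r$ in the curve graph is $o(\log\log\log r/\log r)$. The second condition allows infinite entropy, and we show that it is sharp.
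\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $m$ punctures, where $3g-3+m\geq 2$. Its \emph{mapping class group} $\MCG$ consists of the isotopy classes of orientation preserving diffeomorphisms. This group acts on the \emph{curve graph} $(\CG,d)$, which is Gromov hyperbolic \cite{MM99}. The Gromov boundary $\partial\CG$ is the space of \emph{minimal filling geodesic laminations} \cite{K99,H06}. Such a lamination cuts $S$ into finitely many ideal polygons with at most one puncture each, and we call the list of these polygons its \emph{type}. The lamination is \emph{maximal} if only triangles and once punctured monogons occur. The type of a pseudo-Anosov mapping class is the type of its attracting lamination. The mapping class \emph{belongs to the principal stratum} if this lamination is maximal.

A probability measure $\mu$ on $\MCG$ generates the \emph{random walk} $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. We call $\mu$ \emph{non-elementary} if the semigroup $\Gamma$ generated by its support contains two independent pseudo-Anosov elements. Fix a vertex $c$ of $\CG$. For non-elementary $\mu$, the sequence $w_nc$ converges almost surely to a point of $\partial\CG$, whose law $\nu$ is the \emph{hitting measure} \cite{MT18}. The \emph{Poisson boundary} is the space of ergodic components of the time shift on sample paths. It has $(\partial\CG,\nu)$ as a quotient, and the problem is to decide when the two agree.

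Kaimanovich and Masur \cite{KM96} identified the Poisson boundary for measures with finite \emph{entropy} $H(\mu)=-\sum_h\mu(h)\log\mu(h)$ and finite logarithmic moment in Teichm\"uller space. Maher and Tiozzo \cite{MT18} weakened the moment condition to $\sum_h\mu(h)\log^+d(c,hc)<\infty$. Gadre and Maher \cite{GM18} proved that the Teichm\"uller geodesic of a typical biinfinite path lies in the principal stratum, provided that $\mu$ has finite first moment in a word metric and some pseudo-Anosov element of $\Gamma$ belongs to that stratum. Our starting point is the following theorem of Hamenst\"adt \cite[Theorem 1]{H25}. If a non-elementary measure $\mu$ has finite entropy \emph{and} finite logarithmic moment in $\CG$, \emph{and} $\Gamma$ contains a pseudo-Anosov element in the principal stratum, then the Poisson boundary is realized on the space of minimal and maximal laminations with the Hausdorff topology.

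The moment condition is known to be dispensable. Chawla, Forghani, Frisch and Tiozzo \cite{CFFT22} showed that the Gromov boundary is the Poisson boundary for every generating measure of finite entropy on an acylindrically hyperbolic group. Some hypothesis is needed, since Chawla and Frisch \cite{CF25} constructed measures of infinite entropy for which this fails. For infinite entropy, the closest positive result we know of is due to Forghani and Tiozzo \cite{FT19}. It concerns free semigroups, where there is no cancellation, and assumes that the length of a step has finite entropy, which is implied by a finite logarithmic moment.

We show that the entropy condition can be dropped as well, under a tail bound weaker than a finite logarithmic moment. We also remove the assumption on the principal stratum.

\begin{theorem}\label{poisson}
Let $\mu$ be a non-elementary probability measure on $\MCG$ whose support generates the semigroup $\Gamma$. Assume that either $\mu$ has finite entropy, or
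\begin{equation}\label{tail}
\mu\{h: d(c,hc)>r\}=o\left(\frac{\log\log\log r}{\log r}\right)\qquad(r\to\infty).
\end{equation}
Then the Poisson boundary is realized by the hitting measure on the space of minimal filling geodesic laminations of a single type $\kappa(\Gamma)$, with the Hausdorff topology.

Among the types of the pseudo-Anosov elements of $\Gamma$, exactly one has the largest number of polygons, and this one is $\kappa(\Gamma)$. In particular, the laminations are maximal if and only if $\Gamma$ contains a pseudo-Anosov element in the principal stratum.
\end{theorem}

For example, (\ref{tail}) holds for every measure supported on finitely many curve stabilizers, because $d(c,hc)$ is then bounded on the support. So one may take arbitrarily heavy tailed powers of finitely many Dehn twists. Such measures can have infinite entropy.

The rate in (\ref{tail}) is the true threshold.

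\begin{theorem}\label{sharp}
For every $\epsilon>0$ there is a non-elementary probability measure $\mu$ on $\MCG$ with
\[\mu\{h: d(c,hc)>r\}\leq\epsilon\,\frac{\log\log\log r}{\log r}\qquad\text{for all large }r\]
whose Poisson boundary cannot be realized on $\partial\CG$. Its support generates $\MCG$ as a group and contains a pseudo-Anosov element in the principal stratum.
\end{theorem}

More precisely, Theorem \ref{dichotomy} determines all tail bounds which force the Poisson boundary to be $(\partial\CG,\nu)$.

Both cases of Theorem \ref{poisson} come from one statement which is not specific to surfaces. Let a countable group $G$ act on a countable connected hyperbolic graph $X$ with base vertex $o$. Call a probability measure on $G$ non-elementary if the semigroup generated by its support contains two loxodromic elements with disjoint fixed point sets. We write $\N=\{0,1,2,\dots\}$.

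\begin{defi}
The \emph{radial entropy} of $\mu$ is the infimum of all $\epsilon>0$ with the following property. There are sets $A_n\subset\N$ with $\#A_n\leq e^{\epsilon n}$ such that, with positive probability, $d(o,w_no)\in A_n$ for infinitely many $n$.
\end{defi}

\begin{theorem}\label{radial}
If the action of $G$ on $X$ is acylindrical and $\mu$ is non-elementary with radial entropy zero, then $\partial X$ with the hitting measure is the Poisson boundary of $(G,\mu)$.
\end{theorem}

The radial entropy vanishes under condition (\ref{tail}). To our knowledge, the resulting statement is new even for measures with finite logarithmic moment on a free group of rank two. The radial entropy also vanishes if $H(\mu)<\infty$. For generating measures this case is the theorem of \cite{CFFT22}, and we include a short proof which covers semigroups.

Section \ref{sec:radial} contains the proof of Theorem \ref{radial} and the two vanishing results. In Section \ref{sec:words} we construct the examples for Theorem \ref{sharp} on a free semigroup. Section \ref{sec:type} determines the type of the limit lamination for every non-elementary measure. Theorems \ref{poisson} and \ref{sharp} are deduced in Section \ref{sec:random}. The results of \cite{CFFT22,CF25,H25} are not used in the proofs.

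\section{Radial entropy}\label{sec:radial}

Let $\mu$ be a probability measure on a countable group $G$, with convolution powers $\mu^{(n)}$, and let $\Gamma$ be the semigroup generated by its support. We work on $(\Omega,\PP)=(G^{\Z},\mu^{\Z})$, with coordinates $g_i$ and the ergodic shift $T$ given by $g_i\circ T=g_{i+1}$. Define $w_n$ for all $n\in\Z$ by $w_0=e$ and $w_n=w_{n-1}g_n$. Then $w_n\circ T^k=w_k^{-1}w_{n+k}$. The sequence $(w_{-n})_{n\geq0}$ is a random walk for the reflected measure $h\mapsto\mu(h^{-1})$, and it is independent of $(w_n)_{n\geq0}$.

A \emph{boundary map} is a measurable function $\eta$ of $g_1,g_2,\dots$, with values in a standard Borel $G$-space, such that $\eta=g_1(\eta\circ T)$ almost surely. The Poisson boundary is given by a boundary map of which every other one is a function. Up to null sets, this map generates the $\sigma$-algebra of \emph{invariant events} $\{(w_n)_{n\geq0}\in E\}$, where $E\subset G^{\N}$ is a Borel set invariant under the time shift (see \cite{Ka00}). We call a boundary map \emph{maximal} if it generates this $\sigma$-algebra.

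Let $\eta$ be a boundary map with law $\lambda$. We have $\eta=w_n(\eta\circ T^n)$, where $\eta\circ T^n$ is independent of $g_1,\dots,g_n$. Hence $\lambda=\sum_x\mu^{(n)}(x)\,x\lambda$. So the density $K_\eta(x,\cdot)=d(x\lambda)/d\lambda$ exists for $x\in\Gamma$, and for $x_i$ in the support of $\mu$,
\begin{equation}\label{cond}
\PP(g_1=x_1,\dots,g_n=x_n\mid\eta)=\mu(x_1)\cdots\mu(x_n)\,K_\eta(x_1\cdots x_n,\eta).
\end{equation}
The chain rule $K_\eta(xy,b)=K_\eta(x,b)K_\eta(y,x^{-1}b)$ gives
\begin{equation}\label{cocycle}
K_\eta(w_n,\eta)=\prod_{i=0}^{n-1}K_\eta(g_1,\eta)\circ T^i.
\end{equation}
The factors are almost surely positive, because given $g_1=x$ the law of $\eta$ is $K_\eta(x,\cdot)\lambda$.

We begin with a version of Kaimanovich's maximality criterion \cite{Ka00} which has no finiteness assumption. The argument follows his, except that we never integrate the two conditional informations separately. Their difference always has an expectation.

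\begin{proposition}\label{criterion}
Let $\xi:\Omega\to B$ be a boundary map. Suppose that for every $\epsilon>0$ there are a constant $C$ and sets $Z_n(b)\subset G$, depending measurably on $b\in B$, such that $\#Z_n(b)\leq Ce^{\epsilon n}$ and
\[\PP\big(w_n\in Z_n(\xi)\text{ for infinitely many }n\geq1\big)>0.\]
Then $\xi$ is maximal.
\end{proposition}

\begin{proof}
Let $\eta$ be the map to the Poisson boundary, with law $\lambda$, and write $\xi=\pi(\eta)$. Put
\[\rho=\frac{K_\xi(g_1,\xi)}{K_\eta(g_1,\eta)},\qquad f=-\log\rho.\]
Since $\pi_*\lambda$ is the law of $\xi$,
\[\EE\rho=\sum_x\mu(x)\int_{\{K_\eta(x,\cdot)>0\}}K_\xi(x,\pi(b))\,d\lambda(b)\leq1.\]
As $f\geq1-\rho$, the negative part of $f$ is integrable and $\EE f\in[0,\infty]$. By the ergodic theorem, $\frac1n\sum_{i<n}f\circ T^i\to\EE f$ almost surely.

Let $P_n(x,b)=\mu^{(n)}(x)K_\xi(x,b)$. By (\ref{cond}), we have $P_n(x,\xi)=\PP(w_n=x\mid\xi)$ and $\mu^{(n)}(x)K_\eta(x,\eta)\leq1$. Thus (\ref{cocycle}) yields
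\begin{equation}\label{birkhoff}
\sum_{i=0}^{n-1}f\circ T^i=\log\frac{K_\eta(w_n,\eta)}{K_\xi(w_n,\xi)}\leq-\log P_n(w_n,\xi).
\end{equation}
Fix $\epsilon>0$. Conditioning on $\xi$, we find
\[\PP\big(w_n\in Z_n(\xi),\ P_n(w_n,\xi)\leq e^{-2\epsilon n}\big)\leq Ce^{-\epsilon n}.\]
By the Borel--Cantelli lemma and the hypothesis, with positive probability the right hand side of (\ref{birkhoff}) is at most $2\epsilon n$ for infinitely many $n$. Hence $\EE f\leq2\epsilon$, and as $\epsilon$ was arbitrary, $\EE f=0$.

The nonnegative function $f-(1-\rho)$ therefore has integral at most zero. It vanishes only where $\rho=1$, so $\rho=1$ almost surely. By (\ref{cocycle}), for every $x\in\Gamma$ we have $K_\eta(x,\cdot)=K_\xi(x,\pi(\cdot))$ $\lambda$-almost everywhere on $\{K_\eta(x,\cdot)>0\}$. Both sides have integral one, so they agree $\lambda$-almost everywhere. Now (\ref{cond}) shows that $\PP(A\mid\eta)=\PP(A\mid\xi)$ for all cylinder sets $A$ in $g_1,g_2,\dots$, and hence for all events depending on these variables. For an $\eta$-measurable event this reads $1_A=\PP(A\mid\xi)$. So $\xi$ is maximal.
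\end{proof}

For the rest of this section, $G$ acts on a countable connected hyperbolic graph $X$ and $\mu$ is non-elementary. Write $|h|=d(o,ho)$, and let $\delta\geq0$ be such that Gromov products satisfy
\[(x|z)_u\geq\min\{(x|y)_u,(y|z)_u\}-\delta.\]
We assume that the action is \emph{acylindrical}: for every $R$ there are $L,N$ such that, for any two vertices at distance at least $L$, at most $N$ elements of $G$ move both of them by at most $R$.

By \cite[Theorem 1.1]{MT18}, which has no moment or entropy hypothesis, the limit $\xi^+=\lim_{n\to\infty}w_no\in\partial X$ exists almost surely. Its law $\nu$ has no atoms and is the only $\mu$-stationary probability measure on $\partial X$. The same applies to $\xi^-=\lim_{n\to\infty}w_{-n}o$ and the reflected measure. The points $\xi^\pm$ are independent, hence almost surely distinct, and $\xi^\pm\circ T=g_1^{-1}\xi^\pm$. Two sequences which converge to distinct boundary points have bounded mutual Gromov products. In particular,
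\begin{equation}\label{bounded}
\sup_{i\leq0\leq j}(w_io|w_jo)_o<\infty\quad\text{almost surely.}
\end{equation}

The next lemma says that, with definite probability, $\xi^+$ and $|w_n|$ leave only boundedly many choices for $w_n$. Counting group elements along a geodesic by acylindricity is an idea of \cite{MT18}.

\begin{lemma}\label{pin}
There are $N,p>0$ and sets $Z(r,\zeta)\subset G$ for $r\in\N$, $\zeta\in\partial X$, measurable in $\zeta$ and of cardinality at most $2N$, such that for all $n\geq1$,
\[\PP\big(w_n\in Z(|w_n|,\xi^+)\mid g_1,\dots,g_n\big)\geq p.\]
\end{lemma}

\begin{proof}
Let $a,b\in\Gamma$ be loxodromic with disjoint fixed point sets. Since $\nu$ has no atoms, there is $C>0$ such that $(a^io|b^jo)_o\leq C-\delta$ for all $i,j\geq0$, and
\begin{equation}\label{escape}
\PP\big((t^{-i}o|w_jo)_o\leq C\text{ for all }i,j\geq0\big)\geq1/2\qquad(t=a,b).
\end{equation}
Put $K=3C+\delta$. Let $V(r,\zeta)$ be the set of vertices $x$ such that $|d(o,x)-r|\leq K$ and $\zeta$ lies in the closure of $\{z\in X:(x|z)_o\geq r-K\}$. For $x,x'\in V(r,\zeta)$, two applications of hyperbolicity give $(x|x')_o\geq r-K-2\delta$. So $V(r,\zeta)$ has diameter at most $R=4K+4\delta$.

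Let $L,N$ be the acylindricity constants for $R$. Choose $k\geq 1$ so that $|a^k|$ and $|b^k|$ exceed $\max\{L,2C+\delta\}$. Define
\[Z(r,\zeta)=\bigcup_{s\in\{a^k,b^k\}}\{h\in G: ho\in V(r,\zeta),\ hso\in V(r+|s|,\zeta)\}.\]
For fixed $h$ and $r$, the condition $h\in Z(r,\zeta)$ is closed in $\zeta$. If $h,h'$ lie in the set indexed by $s$, then $h^{-1}h'$ moves both $o$ and $so$ by at most $R$. Hence $\#Z(r,\zeta)\leq2N$.

Now fix $g_1,\dots,g_n$ and write $w=w_n$, $r=|w|$. By the choice of $C$, there is $s\in\{a^k,b^k\}$ with $(w^{-1}o|so)_o\leq C$. Let $n_s\geq 1$ be the least integer with $\mu^{(n_s)}(s)>0$, and put $x=wo$, $y=wso$. By (\ref{escape}), with conditional probability at least $\mu^{(n_s)}(s)/2$ we have $w_{n+n_s}=ws$ and
\[(x|z)_y\leq C\qquad\text{for all }z=w_jo,\ j\geq n+n_s.\]
It suffices to show that $w\in Z(r,\xi^+)$ on this event.

We have $(o|y)_x\leq C$ and $(y|z)_x=|s|-(x|z)_y>C+\delta$. Hyperbolicity then forces $(o|z)_x\leq C+\delta$. It follows that $(x|z)_o\geq r-C-\delta$ and
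\[r+|s|-2C\leq d(o,y)\leq r+|s|,\qquad d(o,z)\geq r+|s|+d(y,z)-4C-2\delta.\]
Thus $(y|z)_o\geq r+|s|-K$. The points $z$ converge to $\xi^+$, so $x\in V(r,\xi^+)$ and $y\in V(r+|s|,\xi^+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
Given $\epsilon>0$, take sets $A_n$ as in the definition of radial entropy, and put $Z_n(\zeta)=\bigcup_{r\in A_n}Z(r,\zeta)$. Then $\#Z_n(\zeta)\leq2Ne^{\epsilon n}$. Consider the events
\[E_n=\{|w_n|\in A_n\},\qquad F_n=\{w_n\in Z(|w_n|,\xi^+)\}.\]
Decompose $\bigcup_{n\geq k}E_n$ according to the first $n\geq k$ for which $E_n$ occurs. The $n$-th piece is determined by $g_1,\dots,g_n$, so Lemma \ref{pin} gives
\[\PP\Big(\bigcup_{n\geq k}(E_n\cap F_n)\Big)\geq p\,\PP\Big(\bigcup_{n\geq k}E_n\Big)\geq p\,\PP(\limsup E_n)>0.\]
Letting $k\to\infty$, we see that with positive probability $w_n\in Z_n(\xi^+)$ infinitely often. Proposition \ref{criterion} completes the proof.
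\end{proof}

We now give two sufficient conditions for the radial entropy to vanish. The proof of the first uses the idea from \cite{CFFT22} of recording the increments in rare bad time intervals. The pivot estimates of that paper are replaced by (\ref{bounded}).

\begin{proposition}\label{finiteentropy}
If $H(\mu)<\infty$, then the radial entropy of $\mu$ is zero.
\end{proposition}

\begin{proof}
Fix an integer $K\geq1$. Call $t\in\Z$ a \emph{cut time} if $(w_io|w_jo)_{w_to}\leq K$ whenever $i\leq t\leq j$. Call an index $i$ \emph{good} if $i-1$ and $i$ are cut times and $|g_i|\leq K$, and \emph{bad} otherwise. Put $Y_i=g_i$ for bad $i$, and $Y_i=*$ for good $i$. This sequence is stationary. By (\ref{bounded}), $\PP(Y_1=*)\to1$ as $K\to\infty$. Since $\PP(Y_1=h)\leq\mu(h)$ and $-t\log t$ increases on $[0,1/e]$, dominated convergence shows that the entropy $H(Y_1)$ tends to zero as $K\to\infty$.

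The values $Y_1,\dots,Y_n$ determine a partition of $\{1,\dots,n\}$ into single good indices and maximal runs of bad indices. Write its blocks as $(t_j,t_{j+1}]$, where $0=t_0<\dots<t_k=n$. Every $t_j$ with $0<j<k$ is a cut time. Therefore
\[0\leq\sum_{j<k}|w_{t_j}^{-1}w_{t_{j+1}}|-|w_n|\leq2Kn.\]
The summands for bad runs are determined by $Y_1,\dots,Y_n$, and the others add up to at most $Kn$. So given $Y_1,\dots,Y_n$, there are at most $3Kn+1$ possibilities for $|w_n|$, and
\[H(|w_n|)\leq nH(Y_1)+\log(3Kn+1).\]
As $K$ is arbitrary, $H(|w_n|)=o(n)$.

For $\epsilon>0$ let $A_n=\{r:\PP(|w_n|=r)\geq e^{-\epsilon n}\}$. Then $\#A_n\leq e^{\epsilon n}$, and Markov's inequality gives $\PP(|w_n|\notin A_n)\leq H(|w_n|)/(\epsilon n)\to0$. So almost surely $|w_n|\in A_n$ infinitely often.
\end{proof}

Let $\theta$ be a probability measure on $[0,\infty)$, let $D_1,D_2,\dots$ be independent with law $\theta$, and put $M_n=\max_{i\leq n}\log^+D_i$. The value of $\liminf M_n/n\in[0,\infty]$ does not change if finitely many $D_i$ are changed, so it is almost surely constant. We call $\theta$ \emph{tame} if this constant is zero.

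\begin{proposition}\label{tameentropy}
If $\theta$ is tame and $\mu\{h:|h|>r\}\leq\theta(r,\infty)$ for all large $r$, then the radial entropy of $\mu$ is zero.
\end{proposition}

\begin{proof}
For some $r_0\geq1$ we can couple the two sequences so that $|g_i|\leq\max\{r_0,D_i\}$ for all $i\geq1$. Then $|w_n|\leq nr_0e^{M_n}$. For each $\epsilon>0$, almost surely $|w_n|+1\leq e^{\epsilon n}$ for infinitely many $n$. Take $A_n=\{r\in\N:r+1\leq e^{\epsilon n}\}$.
\end{proof}

The growth of partial maxima is a classical subject, see \cite{BN61}. We prove the special case that we need.

\begin{lemma}\label{maxima}
If $\theta(r,\infty)=o(\log\log\log r/\log r)$, then $\theta$ is tame. If there is $\gamma>0$ with $\theta(r,\infty)\geq\gamma\log\log\log r/\log r$ for all large $r$, then $\theta$ is not tame.
\end{lemma}

\begin{proof}
Write $F(t)=\theta(e^t,\infty)$. In the first case, fix $\epsilon>0$ and let $n_k=2^{k^2}$. Then $n_kF(\epsilon n_k)=o(\log k)$. The events
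\[\{\log^+D_i\leq\epsilon n_k\text{ for all }n_{k-1}<i\leq n_k\}\]
are independent. For large $k$, the $k$-th one has probability at least $\exp(-2n_kF(\epsilon n_k))\geq1/k$. So almost surely infinitely many of them occur. On the other hand,
\[\PP(M_{n_{k-1}}>\epsilon n_k)\leq n_{k-1}F(\epsilon n_k)=o(4^{-k}\log k)\]
is summable. Hence almost surely $M_{n_k}\leq\epsilon n_k$ infinitely often.

In the second case let $\epsilon=\gamma/8$. For large $k$,
\[\PP(M_{2^k}\leq\epsilon2^{k+1})\leq\exp\big(-2^kF(\epsilon2^{k+1})\big)\leq k^{-2}.\]
So almost surely $M_{2^k}>\epsilon2^{k+1}$ for all large $k$. Since $M_n$ is non-decreasing, $M_n>\epsilon n$ for all large $n$.
\end{proof}

\section{Words which encode their length}\label{sec:words}

In this section we show that every tail which is not tame admits a counterexample on a free semigroup. Let $\Sigma=\{0,\dots,q-1\}$ with $q\geq2$, and let $\|v\|$ be the length of a word $v$ over $\Sigma$. A random walk on the free semigroup over $\Sigma$ converges to the infinite word $y=g_1g_2\cdots$.

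\begin{proposition}\label{free}
Let $\theta$ be a probability measure on $[0,\infty)$ which is not tame, and let $\Lambda\geq1$. There is a probability measure $\mu$ on the nonempty words over $\Sigma$ with the following properties.
\begin{enumerate}
\item The support of $\mu$ contains $\Sigma$, and $\mu\{v:\Lambda\|v\|>r\}\leq\theta(r,\infty)$ for $r\geq\Lambda$.
\item The letters of the limit word $y$ are independent and uniformly distributed.
\item Some invariant event does not agree almost surely with any event determined by $y$.
\end{enumerate}
\end{proposition}

As in \cite{CF25}, the measure is obtained from a simple random walk by a randomized stopping time. Our stopping rule is different: the first letters of each step spell out its length. Typical ways of cutting a given $y$ into such steps only visit a sparse set of positions. The invariant event will be that the walk visits this set infinitely often.

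The number of letters to be read is a random \emph{label}, whose law we choose first.

\begin{lemma}\label{labels}
There are $\alpha>0$, $n_0\geq1$ and a probability measure $p$ on $\N$ with $p(0)>0$ such that the following holds.
\begin{enumerate}
\item $p\{\ell\geq1:2\Lambda q^\ell>r\}\leq\theta(r,\infty)$ for all $r\geq 0$.
\item For the product measure of $p$, the set $\mathcal G$ of sequences $(\ell_i)_{i\geq1}$ which satisfy
\begin{equation}\label{typical}
\alpha n\leq\max_{i\leq n}\ell_i\leq n^3,\qquad\prod_{i\leq n}p(\ell_i)\geq q^{-\alpha n/2}\qquad\text{for all }n\geq n_0
\end{equation}
has positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_i$ be independent and uniform in $(0,1)$. Write $D_i=D(U_i)$, where $D$ is a non-increasing function which pushes Lebesgue measure forward to $\theta$. Put
\[k_i=\big\lfloor\min\{\log_q^+(D_i/(2\Lambda)),\,U_i^{-2}\}\big\rfloor.\]
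Both entries of the minimum are non-increasing in $U_i$, so their maxima over $i\leq n$ are attained at the same index. Since $\sum_n(1-n^{-1/2})^n<\infty$, almost surely $\max_{i\leq n}U_i^{-2}\geq n$ for large $n$. As $\theta$ is not tame, there is therefore $\alpha>0$ such that almost surely $\max_{i\leq n}k_i\geq\alpha n$ for large $n$. Also $\PP(k_n>n^3)\leq n^{-3/2}$, so almost surely $\max_{i\leq n}k_i\leq n^3$ for large $n$.

For $L\geq1$ put $\ell_i=k_i$ if $k_i\geq L$, and $\ell_i=0$ otherwise. Let $p$ be the law of $\ell_1$. If $\ell_1\geq1$ then $2\Lambda q^{\ell_1}\leq D_1$, which proves the first assertion. The two eventual bounds on the maxima persist, with the same $\alpha$.

The integer valued variable $k_1\leq U_1^{-2}$ has finite logarithmic moment, hence finite entropy. So $H(p)\to0$ and $p(0)\to1$ as $L\to\infty$. Choose $L$ with $p(0)>0$ and $H(p)<\frac\alpha2\log q$. By the law of large numbers, the bound on the product in (\ref{typical}) then also holds almost surely for large $n$. Any sufficiently large $n_0$ will do.
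\end{proof}

Given $y=(y_j)_{j\geq0}\in\Sigma^{\N}$, labels $(\ell_i)_{i\geq1}$ and a starting position $x_0\in\N$, define a \emph{parsing} of $y$ by the positions
\[x_{n+1}=x_n+q^{\ell_{n+1}}+\sum_{0\leq j<\ell_{n+1}}y_{x_n+j}\,q^j\qquad(n\geq0).\]
Its \emph{windows} are the sets $I_n=\{x_n,\dots,x_n+\ell_{n+1}\}$. Since $q^\ell\geq\ell+1$, we have $I_n\subset[x_n,x_{n+1})$. Changing $y$ outside the windows does not change the parsing.

Call a random infinite word \emph{uniform} if its letters are independent and uniformly distributed. Suppose that $y$ is uniform, and that $x_0$ and the labels are fixed. Each subword $y_{x_{n-1}}\cdots y_{x_n-1}$ ends at a stopping time, so these subwords are independent. The law of the $n$-th one depends only on $\ell_n$, and its length is uniformly distributed on the integers in $[q^{\ell_n},2q^{\ell_n})$.

Now take $x_0=0$, and let the labels be independent with law $p$ and independent of $y$. The subwords $g_n=y_{x_{n-1}}\cdots y_{x_n-1}$ are then independent with a common law, and we define $\mu$ to be this law. The random walk is $w_n=y_0\cdots y_{x_n-1}$, with limit $y$. The label $0$ produces a single uniform letter. So the first two assertions of Proposition \ref{free} follow from Lemma \ref{labels}.

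For $y\in\Sigma^{\N}$ let $W(y)\subset\N$ be the union of all windows of all parsings of $y$ which start at $0$ and have labels in $\mathcal G$. Let $W_N(y)$ be the corresponding union of the windows $I_0,\dots,I_{N-1}$. It is a finite set, because $\mathcal G$ has only finitely many initial segments of length $N$.

\begin{lemma}\label{sparse}
\begin{enumerate}
\item There is $C_1$ such that $\#(W(y)\cap[0,R])\leq C_1R^{2/3}$ for all $y$ and all $R\geq1$.
\item Let $y,y'$ be independent uniform words. Let $y''$ agree with $y$ on $W(y)$ and with $y'$ elsewhere. Then $y''$ is uniform and $W(y'')=W(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For labels in $\mathcal G$ and $n\geq n_0$ we have $x_n\geq q^{\alpha n}$. Thus $W(y)\cap[0,R]\subset W_N(y)$, where $N=\max\{n_0,\lfloor\alpha^{-1}\log_qR\rfloor+1\}$. By (\ref{typical}), $\mathcal G$ has at most $q^{\alpha N/2}$ initial segments of length $N$. Each contributes $N$ windows with at most $N^3+1$ elements. So
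\[\#(W(y)\cap[0,R])\leq N(N^3+1)q^{\alpha N/2}=O\big((1+\log R)^4R^{1/2}\big),\]
which proves the first part.

By induction along each parsing, a word which agrees with $y$ on $W_N(y)$ has the same set $W_N$. This shows $W(y'')=W(y)$. It also shows that for finite $A$ the event $\{W_N(y)=A\}$ depends only on $y|_A$. Given this event and $y|_A$, the remaining letters of $y$ are therefore still independent and uniform. Hence the word which agrees with $y$ on $W_N(y)$ and with $y'$ elsewhere is uniform. These words converge to $y''$ as $N\to\infty$.
\end{proof}

\begin{lemma}\label{avoid}
With positive probability, $\|w_n\|\notin W(y)$ for all large $n$.
\end{lemma}

\begin{proof}
First fix $y$ and a label sequence in $\mathcal G$. Parse a uniform word $y'$, starting at an independent position $x_0$ which is uniform in $\{0,\dots,Q-1\}$. Put $R_n=\max\{Q,q^{\ell_1},\dots,q^{\ell_n}\}$. Then $x_n$ is a sum of independent variables, one of which is uniform on $R_n$ integers. So $x_n$ takes each value with probability at most $1/R_n$.

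Moreover $x_n\leq(2n+1)R_n$ and $\ell_{n+1}\leq(n+n_0)^3$, so $I_n\subset[0,C_2(n+1)^3R_n]$. By the first part of Lemma \ref{sparse},
\[\PP(I_n\cap W(y)\neq\emptyset)\leq(\ell_{n+1}+1)\frac{C_1\big(C_2(n+1)^3R_n\big)^{2/3}}{R_n}\leq C_3(n+1)^5R_n^{-1/3}.\]
The constants do not depend on $y$, $Q$, $n$ or the labels. We have $R_n\geq Q$ for all $n$, and $R_n\geq q^{\alpha n}$ for $n\geq n_0$. By dominated convergence, we can choose $Q$, independently of $y$ and the labels, so that the sum of these bounds over $n\geq0$ is at most $1/2$.

Now let $y$ be uniform and let the labels be independent with law $p$, with $y$, $y'$, $x_0$ and the labels all independent. With positive probability the labels lie in $\mathcal G$ and all windows of the parsing of $y'$ from $x_0$ miss $W(y)$. In this case the word $y''$ from Lemma \ref{sparse} agrees with $y'$ on these windows. So its parsing from $x_0$ is the same, and misses $W(y)=W(y'')$.

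The word $y''$ is uniform and independent of $x_0$ and the labels. Hence there is a fixed $k\in\N$ such that, with positive probability, the parsing of a uniform word $y$ from $k$ with independent random labels never visits $W(y)$. The parsing from $0$ arrives at $k$ if its first $k$ labels vanish. This has probability $p(0)^k>0$, and it is independent of $y$ and of the later labels. Since $\|w_n\|$ is the $n$-th position of the parsing from $0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
It remains to prove the third assertion. Let $E$ be the event that $\|w_n\|\in W(y)$ for infinitely many $n$. Since $y$ is the limit of the words $w_n$, this event is invariant. It occurs whenever the labels lie in $\mathcal G$. The labels are independent of $y$, so $\PP(E\mid y)>0$ almost surely. If $E$ were determined by $y$ up to a null set, this would force $\PP(E)=1$, contradicting Lemma \ref{avoid}.
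\end{proof}

\section{The type of the limit lamination}\label{sec:type}

We return to $G=\MCG$, $X=\CG$ and $o=c$. The loxodromic elements are exactly the pseudo-Anosov mapping classes \cite{MM99}. We write $\phi^+,\phi^-$ for the attracting and repelling fixed points of such an element $\phi$. In this section there is no assumption on entropy or tails.

\begin{proposition}\label{type}
Let $\mu$ be non-elementary. Among the types of the pseudo-Anosov elements of $\Gamma$, exactly one has the largest number of polygons. If $\kappa(\Gamma)$ denotes this type, then $\nu$-almost every lamination is of type $\kappa(\Gamma)$.
\end{proposition}

We use the following standard facts.

(a) The topology of $\partial\CG$ is the \emph{coarse Hausdorff topology}: $\zeta_i\to\zeta$ if every Hausdorff accumulation point of $(\zeta_i)$ contains $\zeta$. In this case, every accumulation point in the space $\PML$ of projective measured laminations of transverse measures on the $\zeta_i$ is supported on $\zeta$ \cite{K99,H06}. Thus on the set $\mathcal{UE}\subset\partial\CG$ of uniquely ergodic laminations, the projective transverse measure varies continuously. The fixed points of pseudo-Anosov elements lie in $\mathcal{UE}$.

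(b) A non-elementary measure has a stationary measure on $\PML$ which is concentrated on uniquely ergodic minimal filling laminations (\cite[Theorem 2.2.4]{KM96}, see \cite{FM98} for punctured surfaces). By uniqueness of the stationary measure on $\partial\CG$, we have $\xi^\pm\in\mathcal{UE}$ almost surely.

(c) Taking horizontal and vertical measured laminations is a homeomorphism from the space of nonzero marked integrable holomorphic quadratic differentials onto the space of pairs of measured laminations which jointly fill $S$ (\cite{GaM91}, see also \cite{LM08}). Normalize transverse measures to have length one in a fixed hyperbolic metric. By (a), two distinct points $\zeta^-,\zeta^+\in\mathcal{UE}$ then determine a quadratic differential $\Phi(\zeta^-,\zeta^+)$ with vertical lamination $\zeta^+$, and $\Phi$ is continuous. It is $\MCG$-equivariant up to rescaling the two transverse measures.

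(d) Define the \emph{type} of a quadratic differential by listing an ideal $(k+2)$-gon for each zero of order $k$ in $S$, and a once punctured ideal $(k+2)$-gon for each puncture at which the order is $k\geq-1$. We allow saddle connections to end at zeros or punctures. If there is no vertical saddle connection, then the vertical lamination has the same type as the differential \cite{L83}. This applies to $\Phi(\phi^-,\phi^+)$ for every pseudo-Anosov element $\phi$.

Write $\#\kappa$ for the number of polygons in a type $\kappa$. The orders of a quadratic differential add up to $4g-4$. So $\#\kappa\leq4g-4+2m$, with equality exactly for the type of maximal laminations.

\begin{lemma}\label{semicont}
A quadratic differential of type $\kappa$ has a neighborhood in which every type $\kappa'$ that occurs satisfies $\kappa'=\kappa$ or $\#\kappa'>\#\kappa$.
\end{lemma}

\begin{proof}
Choose small disjoint discs about the zeros and punctures. By the argument principle, a nearby differential has the same total order in each disc, and it has no zeros outside the discs. Each disc contains at least one of its zeros or punctures. If each disc contains exactly one, then the types agree.
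\end{proof}

\begin{proof}[Proof of Proposition \ref{type}]
The type of $\Phi(\xi^-,\xi^+)$ is a $T$-invariant function on $\Omega$. By ergodicity it is almost surely equal to a constant $\kappa$. The proposition follows from three statements about $\kappa$.

\emph{Step 1: Almost surely $\xi^+$ is of type $\kappa$.} We use a recurrence argument of the kind introduced in \cite{KM96}. Suppose that the $T$-invariant event that $\Phi(\xi^-,\xi^+)$ has a vertical saddle connection has positive probability. There are only finitely many such saddle connections. So there is a unique rescaling of the two transverse measures for which their total length and the area both equal one. Let $x(\omega)$ be the point of Teichm\"uller space underlying the rescaled differential. By uniqueness, $x(T^n\omega)=w_n^{-1}x(\omega)$.

Choose a compact set $K$ with $\PP(x\in K)>0$. By Poincar\'e recurrence, with positive probability $w_nK\cap K\neq\emptyset$ for infinitely many $n\geq0$. The action on Teichm\"uller space is properly discontinuous, so $w_n$ returns infinitely often to a finite set. This contradicts $w_nc\to\xi^+$. Thus almost surely there is no vertical saddle connection, and (d) applies.

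\emph{Step 2: If $\phi\in\Gamma$ is pseudo-Anosov of type $\kappa'$, then $\kappa'=\kappa$ or $\#\kappa'<\#\kappa$.} Let $U$ be an open neighborhood of $\phi^+$. Since $\nu\{\phi^-\}=0$, we have $(\phi^j\nu)(U)\to1$ as $j\to\infty$. By stationarity $\phi^j\nu\ll\nu$, so $\nu(U)>0$. In the same way, $\phi^-$ lies in the support of the law of $\xi^-$. By independence, $(\xi^-,\xi^+)$ lies in any given neighborhood of $(\phi^-,\phi^+)$ with positive probability. So $\Phi(\phi^-,\phi^+)$ is a limit of differentials of type $\kappa$, and Lemma \ref{semicont} gives the claim.

\emph{Step 3: $\Gamma$ contains a pseudo-Anosov element of type $\kappa$.} For $n\geq1$ let
\[\psi_n=w_nw_{-n}^{-1}=g_1\cdots g_n\,g_{-n+1}\cdots g_0\in\Gamma.\]
The pair $(w_n^{-1},w_{-n}^{-1})$ has the same law as $(w_{-n},w_n)$. By (\ref{bounded}), there is $C$ such that for each $n$, with probability at least $1/2$,
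\begin{equation}\label{corners}
(w_{-n}o|w_no)_o\leq C\quad\text{and}\quad(w_n^{-1}o|w_{-n}^{-1}o)_o\leq C.
\end{equation}
Hence we can fix a path for which (\ref{corners}) holds for infinitely many $n$, and for which $\Phi(\xi^-,\xi^+)$ is defined and of type $\kappa$. For such an $n$, consider the $\psi_n$-invariant sequence of vertices
\[(z_i)_{i\in\Z}=(\dots,\ \psi_n^{-1}o,\ w_{-n}o,\ o,\ w_no,\ \psi_no,\ \psi_nw_no,\ \dots).\]
By (\ref{corners}), $(z_{i-1}|z_{i+1})_{z_i}\leq C$ for all $i$. The distances between consecutive vertices are $|w_{\pm n}|$, which exceed $2C+4\delta+1$ for large $n$. The local-to-global principle for such chains \cite[Lemmas 3.7 and 3.8]{G22} gives $d(z_i,z_k)\geq k-i$ and $(z_i|z_k)_{z_j}\leq C+2\delta$ for $i<j<k$. So $\psi_n$ is loxodromic, and
\[(\psi_n^{\pm j}o|w_{\pm n}o)_o\geq|w_{\pm n}|-C-2\delta\qquad(j\geq1).\]
Therefore $\psi_n^\pm\to\xi^\pm$ along our subsequence. By Lemma \ref{semicont}, the type of $\psi_n$ eventually has at least $\#\kappa$ polygons. By Step 2 it equals $\kappa$.
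\end{proof}

\section{Random walks on the mapping class group}\label{sec:random}

We can now assemble the results from the introduction. The action of $\MCG$ on $\CG$ is acylindrical \cite{Bw08}, so Section \ref{sec:radial} applies.

\begin{proof}[Proof of Theorem \ref{poisson}]
If $H(\mu)<\infty$, the radial entropy vanishes by Proposition \ref{finiteentropy}. If (\ref{tail}) holds, it vanishes by Lemma \ref{maxima} and Proposition \ref{tameentropy}. By Theorem \ref{radial}, the Poisson boundary is $(\partial\CG,\nu)$. By Proposition \ref{type}, $\nu$ is carried by the $\MCG$-invariant set of laminations of type $\kappa(\Gamma)$. The type of maximal laminations has more polygons than any other, so it equals $\kappa(\Gamma)$ exactly when some pseudo-Anosov element of $\Gamma$ has this type.

It remains to check that the Hausdorff and the coarse Hausdorff topology have the same Borel sets. The Hausdorff topology is the finer one. Its Borel $\sigma$-algebra is generated by the sets $\{\zeta:\zeta\cap U\neq\emptyset\}$ with $U\subset S$ open. These sets are open in the coarse Hausdorff topology, by the description of convergence in (a).
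\end{proof}

To transfer the examples of Section \ref{sec:words} we need a suitable free semigroup.

\begin{lemma}\label{pingpong}
There is a finite set $\Sigma\subset\MCG$ which generates $\MCG$ as a group, contains a pseudo-Anosov element in the principal stratum, and freely generates a non-elementary free semigroup.
\end{lemma}

\begin{proof}
Let $a$ be a pseudo-Anosov element in the principal stratum \cite{MS93}, and let $b$ be a pseudo-Anosov element independent of $a$. Choose disjoint compact neighborhoods $A,B\subset\PML$ of $a^+,b^+$ such that $V=A\cup B$ contains neither $a^-$ nor $b^-$. By north-south dynamics, after passing to powers we have $aV\subset A$ and $bV\subset B$. The sets $b^iA$, $i\geq0$, are then pairwise disjoint subsets of $V$.

Let $t_2,\dots,t_{q-1}$ generate $\MCG$. For each $i$ pick $u_i\in\{a,b\}$ with $t_ia^+\neq u_i^-$. For large $N$, the element $s_i=u_i^Nt_ia^N$ maps $V$ into $V$. Put $s_0=s_1=e$ and
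\[\Sigma=\{\sigma_i=b^ias_i:0\leq i<q\}.\]
The sets $\sigma_iV\subset b^iA$ are pairwise disjoint subsets of $V$, so $\Sigma$ freely generates a free semigroup by the ping-pong argument. Since $\sigma_0=a$ and $\sigma_1=ba$, the group generated by $\Sigma$ contains $a$, $b$, all $s_i$ and hence all $t_i$. Finally, a semigroup which generates a non-elementary subgroup of $\MCG$ contains two independent pseudo-Anosov elements \cite[Section 4]{Mah10}.
\end{proof}

The following theorem is the exact form of the tail condition.

\begin{theo}\label{dichotomy}
Let $\theta$ be a probability measure on $[0,\infty)$. Consider the non-elementary probability measures $\mu$ on $\MCG$ such that
\[\mu\{h:d(c,hc)>r\}\leq\theta(r,\infty)\quad\text{for all large }r.\]
\begin{enumerate}
\item If $\theta$ is tame, then the conclusion of Theorem \ref{poisson} holds for all of them.
\item If $\theta$ is not tame, then for one of them the Poisson boundary cannot be realized on $\partial\CG$. This measure can be chosen so that its support generates $\MCG$ as a group and contains a pseudo-Anosov element in the principal stratum, and so that the tail bound also holds for a given word norm.
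\end{enumerate}
\end{theo}

\begin{proof}
The proof of Theorem \ref{poisson} only used that the radial entropy vanishes. So the first part follows from Proposition \ref{tameentropy}.

For the second part, take $\Sigma$ from Lemma \ref{pingpong}. Let $\Lambda\geq1$ be an upper bound for $d(c,\sigma c)$ and for the word norm of $\sigma$, for all $\sigma\in\Sigma$. Identify words over $\Sigma$ with the elements of $\MCG$ which they represent, and let $\mu$ be the measure from Proposition \ref{free}. It is non-elementary and has the required support and tails.

The path $(w_n)$ is a subsequence of the sequence of prefixes of the uniform word $y$. These prefixes form the random walk of the uniform measure on $\Sigma$, whose orbit in $\CG$ converges to the boundary almost surely. Hence $\xi^+$ is a function of $y$. Distinct words represent distinct mapping classes, so the event from Proposition \ref{free} is an invariant event for the walk on $\MCG$. It is not determined by $y$, and so it is not determined by $\xi^+$. Thus $\xi^+$ is not maximal.

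Finally, let $\eta$ be any boundary map with values in $\partial\CG$. Its law is stationary and hence equals $\nu$. For a Borel set $A\subset\partial\CG$ we get
\[\PP(\eta\in A\mid g_1,\dots,g_n)=(w_n\nu)(A)=\PP(\xi^+\in A\mid g_1,\dots,g_n).\]
By martingale convergence, $\eta=\xi^+$ almost surely. So no boundary map to $\partial\CG$ is maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose $\theta$ with $\theta(r,\infty)=\epsilon\log\log\log r/\log r$ for large $r$. By Lemma \ref{maxima} it is not tame, and the second part of Theorem \ref{dichotomy} applies.
\end{proof}

\begin{remark}
The supports of our examples generate $\MCG$ as a group, but not as a semigroup. We do not decide whether the threshold is the same for symmetric or fully supported measures. Without a tail bound, examples with these properties are provided by \cite{CF25}.
\end{remark}

\begin{thebibliography}{CFFT22}

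\bibitem[BN61]{BN61} O.~Barndorff-Nielsen, {\em On the rate of growth of the partial maxima of a sequence of independent identically distributed random variables}, Math. Scand. 9 (1961), 383--394.

\bibitem[Bw08]{Bw08} B.~Bowditch, {\em Tight geodesics in the curve complex}, Invent. Math. 171 (2008), 281--300.

\bibitem[CFFT22]{CFFT22} K.~Chawla, B.~Forghani, J.~Frisch, G.~Tiozzo, {\em The Poisson boundary of hyperbolic groups without moment conditions}, arXiv:2209.02114.

\bibitem[CF25]{CF25} K.~Chawla, J.~Frisch, {\em Non-realizability of the Poisson boundary}, arXiv:2506.14029.

\bibitem[FM98]{FM98} B.~Farb, H.~Masur, {\em Superrigidity and mapping class groups}, Topology 37 (1998), 1169--1176.

\bibitem[FT19]{FT19} B.~Forghani, G.~Tiozzo, {\em Random walks of infinite moment on free semigroups}, Probab. Theory Related Fields 175 (2019), 1099--1122.

\bibitem[GM18]{GM18} V.~Gadre, J.~Maher, {\em The stratum of random mapping classes}, Ergodic Theory Dynam. Systems 38 (2018), 2666--2682.

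\bibitem[GaM91]{GaM91} F.~Gardiner, H.~Masur, {\em Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991), 209--237.

\bibitem[G22]{G22} S.~Gou\"ezel, {\em Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022), 635--671.

\bibitem[H06]{H06} U.~Hamenst\"adt, {\em Train tracks and the Gromov boundary of the complex of curves}, in ``Spaces of Kleinian groups'', London Math. Soc. Lec. Notes 329 (2006), 187--207.

\bibitem[H25]{H25} U.~Hamenst\"adt, {\em On random walks on the mapping class group}, arXiv:2507.09625.

\bibitem[Ka00]{Ka00} V.~Kaimanovich, {\em The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000), 659--692.

\bibitem[KM96]{KM96} V.~Kaimanovich, H.~Masur, {\em The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996), 221--264.

\bibitem[K99]{K99} E.~Klarreich, {\em The boundary at infinity of the curve complex and the relative Teichm\"uller space}, manuscript (1999).

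\bibitem[L83]{L83} G.~Levitt, {\em Foliations and laminations on hyperbolic surfaces}, Topology 22 (1983), 119--135.

\bibitem[LM08]{LM08} E.~Lindenstrauss, M.~Mirzakhani, {\em Ergodic theory of the space of measured laminations}, Int. Math. Res. Not. (2008), rnm126.

\bibitem[Mah10]{Mah10} J.~Maher, {\em Linear progress in the complex of curves}, Trans. Amer. Math. Soc. 362 (2010), 2963--2991.

\bibitem[MT18]{MT18} J.~Maher, G.~Tiozzo, {\em Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018), 187--239.

\bibitem[MM99]{MM99} H.~Masur, Y.~Minsky, {\em Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[MS93]{MS93} H.~Masur, J.~Smillie, {\em Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993), 289--307.

\end{thebibliography}
\end{document}
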